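\documentclass[12pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}

\title{A Constant-Gap Outer Bound for the Two-Agent Vector Gaussian CEO Problem, and the Uncomputability of Its Rate Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the CEO problem for an $M$-dimensional Gaussian source under a covariance distortion constraint. We give an outer bound on the rate-distortion region that is contained in the Ekrem--Ulukus bound for any number of agents. For two agents, it is within $5M$ nats per agent of the region for all system parameters, whereas the gap of the Ekrem--Ulukus bound is unbounded already for $M=2$. Next, we show that the order of this gap is the best possible: no algorithm approximates the weighted sum-rate of the two-agent problem within a computable $o(M)$. In particular, the region has no computable single-letter characterization. The same holds under a trace constraint. The proof determines the optimal performance of a low-rate model to second order and shows, using $\mathrm{MIP}^*=\mathrm{RE}$, that the second-order coefficient is uncomputable.
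\end{abstract}

\section{Introduction}

In the vector Gaussian CEO problem, $L$ agents see an $M$-dimensional Gaussian source in independent Gaussian noises. They compress their observations separately, and a central unit must estimate the source with an error covariance below a prescribed matrix. The problem is to determine which rates make this possible.

The CEO problem goes back to Berger, Zhang and Viswanathan~\cite{BZV}, and its Gaussian version to~\cite{VB}. The scalar Gaussian case was solved in~\cite{Oohama,PTR}, where the Berger--Tung scheme~\cite{Tung} with Gaussian test channels is shown to be optimal.

For vector sources, Tavildar and Viswanath~\cite{TV} bounded the sum-rate, and Chen and Wang~\cite{CW} gave an outer bound for two agents. Ekrem and Ulukus~\cite{EU} strengthened the latter, extended it to any number of agents, and showed that their bound is not tight. Further outer bounds are due to Oohama~\cite{Oohama2} and to Wang and Chen~\cite{WC13,WC14}, whose bounds are tight at high resolution. To our knowledge, none of these bounds has been shown to stay within a fixed distance of the region for all parameters. A guarantee of that kind is known for the difference of two scalar sources, where Wagner~\cite{Wagner} showed that the lattice scheme of Krithivasan and Pradhan~\cite{KP} is within one bit of optimal. Exact solutions are known for the one-helper problem~\cite{RW} and for a determinant constraint~\cite{UAZ}. Optimality of the Gaussian Berger--Tung scheme has also been asserted for the sum-rate~\cite{EUsum} and for a trace constraint~\cite{XW}. Section~\ref{sec:examples} gives counter-examples to these two assertions.

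We first tighten the bound of~\cite{EU} by applying it simultaneously to a family of virtual sources that make the observations conditionally independent. The use of a virtual source is due to~\cite{WTV,WCW}; see also~\cite{Oohama2,WC14}. We then construct a structured code that comes within $5M$ nats per agent of the resulting bound in every two-agent model.

Next, we ask whether the gap can be closed, and show that it cannot. Already for two agents, approximating the region within $o(M)$ would solve the halting problem. Undecidability is known for discrete network coding~\cite{Li}. Our result concerns approximation, and a fixed network with Gaussian sources and quadratic distortion. Its mechanism is as follows. One agent describes a target that is corrupted by weak interference, and the other describes the interference. We prove that every good code of length $n$ essentially selects a subspace of $\R^m\otimes\R^n$ that both agents ignore. Choosing this subspace optimally is as hard as choosing an $n$-dimensional quantum strategy for a nonlocal game, so the theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} applies.

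\section{Problem Statement and the Main Results}

The source is an i.i.d.\ sequence of copies of $X\sim\cN(0,K_X)$ in $\R^M$. Agent $\ell$ observes the corresponding copies of
\begin{equation}
Y_\ell=X+N_\ell,\qquad N_\ell\sim\cN(0,\Sigma_\ell),\qquad \ell=1,\ldots,L, \label{model}
\end{equation}
where $K_X,\Sigma_\ell\succ0$ and $X,N_1,\ldots,N_L$ are independent. In a code of length $n$, agent $\ell$ maps $Y_\ell^n$ to a message $B_\ell$ with at most $e^{nR_\ell}$ values. The distortion of the code is
\[
\hat D=\frac1n\sum_{i=1}^n\mmse(X_i|B_1,\ldots,B_L),
\]
where $\mmse$ is the error covariance matrix of the conditional mean. The region $\cR(D)$ consists of the limits of rate tuples of codes whose distortions converge to a matrix $\preceq D$. We assume
\[
D_{\min}:=\Big(K_X^{-1}+\sum_\ell\Sigma_\ell^{-1}\Big)^{-1}\prec D\preceq K_X .
\]
By time-sharing, the set of achievable rate-distortion pairs is convex, so randomized codes do not enlarge it. Logarithms are natural. For a random vector $Z$ we write $\|Z\|=(\E|Z|^2)^{1/2}$.

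Let $Y=(Y_1,\ldots,Y_L)$ have covariance $K$. For an $LM\times LM$ matrix $P\succeq0$, let $U_P=P^{1/2}Y+N$, where $N$ is an independent standard Gaussian vector, and put
\[
D(P)=\mmse(X|U_P),\qquad \phi_\Gamma(P)=\frac12\log\frac{|I+KP|}{|I+\Gamma P|}.
\]
For $Q=\diag(Q_1,\ldots,Q_L)$, let $Q_{\cA^c}$ be obtained by setting the blocks indexed by $\cA$ to zero. Our outer bound is the following.

\begin{Theo}\label{thm:outer}
Let $\cR^*(D)$ be the set of rate tuples for which there is a $P\succeq0$ with $D(P)\preceq D$ and the following property. For every $\Gamma=\diag(\Gamma_1,\ldots,\Gamma_L)$ with $0\prec\Gamma\preceq K$, there is a $Q=\diag(Q_1,\ldots,Q_L)\succeq P$ such that
\begin{equation}
\sum_{\ell\in\cA}R_\ell\ge\big[\phi_\Gamma(P)-\phi_\Gamma(Q_{\cA^c})\big]^+
+\sum_{\ell\in\cA}\frac12\log|I+\Gamma_\ell Q_\ell| \label{outer}
\end{equation}
for all $\cA\subseteq\{1,\ldots,L\}$. Then $\cR(D)\subseteq\cR^*(D)\subseteq\cR^{\rm EU}(D)$, where $\cR^{\rm EU}(D)$ is the outer bound of~\cite[Theorem~1]{EU}.
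\end{Theo}

For two agents, this bound determines the region up to a constant per dimension.

\begin{Theo}\label{thm:gap}
Let $L=2$. If $(R_1,R_2)\in\cR^*(D)$, then $(R_1+5M,R_2+5M)\in\cR(D)$.
\end{Theo}

The two-agent region is described by its weighted sum-rates
\[
{\rm T}_\mu(D)=\min_{(R_1,R_2)\in\cR(D)}R_1+\mu R_2 .
\]
Our main result is that no computable bound improves the order of the gap in Theorem~\ref{thm:gap}.

\begin{Theo}\label{thm:unc}
Let $L=2$, and let $g$ be a computable function with $g(M)/M\to0$. There is no algorithm that, given rational $K_X,\Sigma_1,\Sigma_2,D,\mu$ with $D_{\min}\prec D\prec K_X$ and $0<\mu\le1$, outputs a number within $g(M)$ of ${\rm T}_\mu(D)$. The same holds if the matrix constraint is replaced by $\tr\hat D\le d$, with $d$ rational and $\tr D_{\min}<d<\tr K_X$.
\end{Theo}

To see what this excludes, consider any region given by an explicit formula with finitely many matrix variables, semi-definite constraints, and rate constraints that are logarithms of determinants. Such a region is semi-algebraic in $(e^{2R_1},e^{2R_2})$. Its weighted sum-rates can therefore be computed to any accuracy by bisection and Tarski's procedure~\cite{Tarski}. By Theorem~\ref{thm:unc}, no such formula gives $\cR(D)$ in general, or even comes within $g(M)$ of it. The region $\cR^*(D)$ has this form, so by Theorem~\ref{thm:gap}, ${\rm T}_\mu(D)$ can be computed within $10M$.

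The three theorems are proved in Sections~\ref{sec:outer}, \ref{sec:gap} and~\ref{sec:unc}.

\section{Ekrem--Ulukus Outer Bound and Two Counter-Examples}\label{sec:examples}

We restate the bound of~\cite{EU} for general observation matrices, after a change of variables.

\begin{Theo}[{\cite[Theorems 1 and 9]{EU}}]\label{thm:EU}
Let a source $\tilde X\sim\cN(0,\tilde K)$, $\tilde K\succ0$, be observed as $H_\ell\tilde X+Z_\ell$, with independent noises $Z_\ell\sim\cN(0,\Gamma_\ell)$, $\Gamma_\ell\succ0$. If $(R_1,\ldots,R_L)$ achieves a distortion $\tilde D\preceq\tilde K$, then there are matrices $0\preceq J_\ell\prec\Gamma_\ell^{-1}$ such that $\tilde K^{-1}+\sum_\ell H_\ell^\top J_\ell H_\ell\succeq\tilde D^{-1}$ and, for all $\cA$,
\[
\sum_{\ell\in\cA}R_\ell\ge\frac12\log^+\frac{|\tilde D^{-1}|}{|\tilde K^{-1}+\sum_{\ell\in\cA^c}H_\ell^\top J_\ell H_\ell|}-\sum_{\ell\in\cA}\frac12\log|I-\Gamma_\ell J_\ell| .
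\]
\end{Theo}

The region $\cR^{\rm EU}(D)$ is the case $\tilde X=X$, $H_\ell=I$, $\Gamma_\ell=\Sigma_\ell$, $\tilde D=D$. The matrices $D_\ell$ of~\cite[Theorem~1]{EU} are $\Sigma_\ell-\Sigma_\ell J_\ell\Sigma_\ell$.

First, we show that the gap of $\cR^{\rm EU}(D)$ is unbounded for $L=M=2$. For $b\ge1$, take
\[
K_X=I,\qquad \Sigma_1^{-1}=\diag(2b,1),\qquad \Sigma_2^{-1}=\diag(1,2b).
\]
Let $D$ have eigenvalue $1/(1+b)$ on $u=(1,1)^\top/\sqrt2$ and eigenvalue $1/2$ on $u^\perp$. The choice $J_1=\diag(b,0)$, $J_2=\diag(0,b)$ gives a point of $\cR^{\rm EU}(D)$ with sum-rate $\frac12\log(8(1+b))$. However, the variance of $u^\top X$ given either observation is at least $1/4$. Revealing one observation to the decoder shows that the other agent needs rate at least $\frac12\log\frac{1+b}4$. The true sum-rate is thus at least $\log\frac{1+b}4$. By Theorem~\ref{thm:gap}, $\cR^*(D)$ improves on $\cR^{\rm EU}(D)$ by at least $\frac12\log b-O(1)$ in sum-rate. This example also contradicts~\cite{EUsum}, where the sum-rate bound of~\cite{EU} is claimed to be tight.

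Second, Theorem~\ref{thm:unc} conflicts with the formula in~\cite[Theorem~1]{XW}. We check directly that this formula fails, by adapting the example of~\cite{KP}. Take
\[
K_X=\diag(1,\tfrac14),\quad h_1=(1,b)^\top,\quad h_2=(0,b)^\top,\quad
\Sigma_\ell^{-1}=\alpha^{-1}h_\ell h_\ell^\top+\alpha I,\quad d=\tfrac34 .
\]
Let agent $\ell$ round $h_\ell^\top Y_\ell$ to a multiple of $1/2$. The difference of the results estimates the first coordinate of $X$ with root mean square error at most $\frac12+\sqrt{2\alpha}$. Estimating the second coordinate by zero meets the trace constraint for small $\alpha$. By Lemma~\ref{lem:KM} below, the difference can be conveyed at rates bounded independently of $b$.

The sum-rate in~\cite{XW} is at least the minimum of $\frac12\log|I+K_X(J_1+J_2)|$ over $0\preceq J_\ell\preceq\Sigma_\ell^{-1}$ with $\tr(K_X^{-1}+J_1+J_2)^{-1}\le\frac34$. As $\alpha\to0$, every limit point of feasible pairs has the form $J_\ell=\beta_\ell h_\ell h_\ell^\top$ with $1/(1+\beta_1)\le\frac34$. The lower limit of the minimum is therefore at least $\frac12\log(b^2/12)$, which is unbounded in $b$.

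\section{Proof of Theorem~\ref{thm:outer}}\label{sec:outer}

For block diagonal $\Gamma\succ0$, put $\pi(P)=P(I+\Gamma P)^{-1}$. Since $\Gamma-\Gamma\pi(P)\Gamma=(\Gamma^{-1}+P)^{-1}$, the map $\pi$ is an order isomorphism from $\{P\succeq0\}$ onto $\{0\preceq J\prec\Gamma^{-1}\}$. It acts blockwise on block diagonal matrices, and
\begin{equation}
I-\Gamma\pi(P)=(I+\Gamma P)^{-1},\qquad
\phi_\Gamma(P)=\tfrac12\log|I+(K-\Gamma)\pi(P)| . \label{pi}
\end{equation}

Take a sequence of codes for a point of $\cR(D)$. Along a subsequence, $\frac1n\sum_i\mmse(Y_i|B_1,\ldots,B_L)$ converges to some $E\preceq K$, where $Y_i$ here denotes the $i$th sample of $Y$. Since $\sum_\ell R_\ell\ge\frac12\log(|K|/|E|)$, we have $E\succ0$. Set $P=E^{-1}-K^{-1}$, so that $E=\mmse(Y|U_P)$.

Let $\tilde X$ be jointly Gaussian with $Y$, with $\E[\tilde X|Y]=FY$. The messages depend only on $Y^n$, so the same encoders achieve for $\tilde X$ the limiting distortion
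\[
\mmse(\tilde X|Y)+FEF^\top=\mmse(\tilde X|U_P).
\]
The choice $\tilde X=X$ gives $D(P)\preceq D$.

Now let $\Gamma\prec K$, and write $Y=\tilde X+Z$ with independent $\tilde X\sim\cN(0,K-\Gamma)$ and $Z\sim\cN(0,\Gamma)$. The distortion achieved for $\tilde X$ is $((K-\Gamma)^{-1}+\pi(P))^{-1}$. We apply Theorem~\ref{thm:EU}, with $H_\ell$ selecting the $\ell$th block, and obtain $J=\diag(J_1,\ldots,J_L)\succeq\pi(P)$. By~(\ref{pi}), $Q=\pi^{-1}(J)\succeq P$ satisfies~(\ref{outer}). If only $\Gamma\preceq K$, we apply this to $(1-1/j)\Gamma$. The resulting matrices $Q$ are bounded, by~(\ref{outer}) with $\cA=\{\ell\}$, and any limit point serves for $\Gamma$. Hence $\cR(D)\subseteq\cR^*(D)$.

For the second inclusion, take $\Gamma=\diag(\Sigma_1,\ldots,\Sigma_L)$ and $H=[I\ \cdots\ I]^\top$. For every $P'\succeq0$,
\[
D(P')^{-1}=K_X^{-1}+H^\top\pi(P')H,\qquad \phi_\Gamma(P')=\frac12\log\frac{|K_X|}{|D(P')|}.
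\]
Since $D(Q)\preceq D(P)\preceq D$, the blocks of $\pi(Q)$ satisfy all the conditions that define $\cR^{\rm EU}(D)$.

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

\subsection{Background}

We use Slepian--Wolf coding and two other standard tools.

\begin{Lem}[\cite{ZF}]\label{lem:dither}
Quantize $\zeta\in\R^M$ with the lattice $(12\Lambda)^{1/2}\mathbb Z^M$ and an independent subtractive dither. The output is $\zeta+N$, where $N$ has mean zero and covariance $\Lambda$, and is independent of $\zeta$ and any side information $V$ jointly. Given $V$ and the dither, the entropy of the lattice point is $h(\zeta+N|V)-\frac12\log|12\Lambda|$.
\end{Lem}

\begin{Lem}[\cite{KM}]\label{lem:KM}
Suppose the two agents hold the two components of an i.i.d.\ sequence of pairs of integer vectors, whose sum $\sigma$ has finite variance. The sequence of sums can be decoded with vanishing error probability if both rates exceed $H(\sigma)$.
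\end{Lem}

For this integer version, both agents apply the same random linear map modulo a prime between $n$ and $2n$. With probability tending to one, all entries of the sum are smaller than $n/2$ in absolute value, so the argument of~\cite{KM} applies.

\subsection{Proof}

Take $\Gamma_1=\frac12\mmse(Y_1|Y_2)$ and $\Gamma_2=\frac12\mmse(Y_2|Y_1)$. Then $\Gamma^{-1}-K^{-1}$ equals $K^{-1}$ with its off-diagonal blocks negated. It is therefore positive definite, and $\Gamma\prec K$. Since $Q_\ell$ dominates the diagonal block $P_{\ell\ell}$, (\ref{outer}) gives
\begin{equation}
R_1\ge r_1,\qquad R_2\ge r_2,\qquad R_1+R_2\ge r_0+r_1+r_2, \label{three}
\end{equation}
where $r_0=\phi_\Gamma(P)$ and $r_\ell=\frac12\log|I+\Gamma_\ell P_{\ell\ell}|$. All three quantities are increasing in $P$; for $r_0$ this follows from~(\ref{pi}).

We may assume that $P=A^\top A$ with $A=[A_1\ A_2]$ of size $M\times2M$. Indeed, $\E[X|U_P]$ is a function of $OU_P$ for some $M\times2M$ matrix $O$ with orthonormal rows. Then $A=OP^{1/2}$ satisfies $A^\top A\preceq P$ and $D(A^\top A)=D(P)$.

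It suffices to let the decoder recover $Z=AY$ plus an uncorrelated noise of covariance $I$, since a linear estimator then attains $D(P)$. By symmetry and time-sharing, it suffices to do so at rates $(r_0+r_1+5M,\ r_2+5M)$. Put
\[
Z_\ell=A_\ell Y_\ell,\qquad \tilde Z_\ell=\E[Z_\ell|Y_{3-\ell}],\qquad C_\ell=I+A_\ell\Gamma_\ell A_\ell^\top .
\]
Then $r_\ell=\frac12\log|C_\ell|$, and $Z_\ell-\tilde Z_\ell$ has covariance at most $2C_\ell$. Choose a basis $w_1,\ldots,w_M$ of determinant $\pm1$ that diagonalizes both quadratic forms $C_1,C_2$. Write $z[j]=w_j^\top z$ and $c_{\ell j}^2=w_j^\top C_\ell w_j$. Thus $r_\ell=\sum_j\log c_{\ell j}$ and $|w_j|\le c_{\ell j}$. The code has three layers.

\emph{Coarse layer.} Agent 1 quantizes $\E[Z|Y_1]=Z_1+\tilde Z_2$ as in Lemma~\ref{lem:dither}, with $\Lambda=I+A\Gamma A^\top$, and sends the output $\bar Z$. Since $\Lambda+AKA^\top\preceq2(I+AKA^\top)$, this takes rate at most
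\[
r_0+\frac M2\log\frac{4\pi e}{12}<r_0+0.53M .
\]
The covariance of $Z-\bar Z$ is at most $\Lambda+2C_2\preceq C_1+3C_2$.

\emph{Integer layer.} Fix $j$. Let $\ell$ be an agent with the smaller value of $c_{\ell j}$, let $\ell'$ be the other agent, and put $c_j=c_{\ell j}$. Agent $\ell$ rounds $Z_\ell[j]/c_j$ to the nearest integer $a_j$, and agent $\ell'$ rounds $\tilde Z_\ell[j]/c_j$ to the nearest integer $b_j$. Then $\|a_j-b_j\|\le1+\sqrt2$, so
\[
H(a_j-b_j)\le\frac12\log\Big(2\pi e\big((1+\sqrt2)^2+\tfrac1{12}\big)\Big)<2.31 .
\]
By Lemma~\ref{lem:KM}, the decoder learns all the differences $a_j-b_j$ at rate $2.31M$ per agent.

\emph{Fine layer.} With $\ell,\ell'$ depending on $j$ as above, define vectors $\zeta_1,\zeta_2$ by
\[
\zeta_\ell[j]=Z_\ell[j]-c_ja_j,\qquad \zeta_{\ell'}[j]=Z_{\ell'}[j]+c_jb_j .
\]
Each agent knows its own vector, and
\begin{equation}
Z[j]=\zeta_1[j]+\zeta_2[j]+c_j(a_j-b_j). \label{recon}
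\end{equation}
We have $|\zeta_\ell[j]|\le c_{\ell j}/2$. Moreover,
\[
\zeta_{\ell'}[j]-\bar Z[j]=(Z-\bar Z)[j]-(Z_\ell-\tilde Z_\ell)[j]+(c_jb_j-\tilde Z_\ell[j])
\]
has norm at most $(2+\sqrt2+\frac12)c_{\ell'j}$.

Each agent $i\in\{1,2\}$ quantizes $\zeta_i$ with $\Lambda=I/2$ and Slepian--Wolf encodes the result against $\bar Z$. Since $(2+\sqrt2+\frac12)^2+\frac12<16$, coordinate $j$ of its output can be predicted from $\bar Z$ with mean square error at most $16c_{ij}^2$. By Lemma~\ref{lem:dither}, the rate needed is at most
\[
r_i+\frac M2\log\frac{32\pi e}{6}<r_i+1.91M .
\]

Substituting the two outputs into~(\ref{recon}) gives $Z$ plus a noise of covariance $I$ that is independent of $(X,Y)$. The decoder projects its final estimate onto a ball whose radius is a large multiple of $\sqrt n$, so decoding errors of vanishing probability contribute vanishing distortion. As $0.53+2.31+1.91<5$, the proof is complete.

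\section{Proof of Theorem~\ref{thm:unc}}\label{sec:unc}

\subsection{A Low-Rate Model and a Matrix Problem}

Let $1\le m\le p$, let $H=[I_m\ 0]^\top$ be of size $p\times m$, and let $G\succ0$ be of size $p\times p$. On blocks of $n$ samples, a matrix such as $G$ acts as $G\otimes I_n$, and we use the same symbol for both. Define
\begin{equation}
\omega(G,m)=\inf_{n,\Pi}\ \frac1n\Big(\|G-\Pi^\perp G\Pi^\perp\|_F^2+mn-\tr\Pi\Big). \label{omega}
\end{equation}
Here $\Pi$ ranges over the orthogonal projections on $\R^p\otimes\R^n$ whose range lies in that of $H$, and $\Pi^\perp=I-\Pi$.

For a two-agent model and $W\succeq0$, define
\[
\Phi(\mu,W)=\inf_{\rm codes}\ R_1+\mu R_2+\tr(W\hat D).
\]
For small $\varepsilon>0$, put
\[
q=\varepsilon^2,\qquad \lambda=\log\frac1\varepsilon,\qquad \mu=\frac{q^2}{2\lambda},\qquad \alpha=q^3 .
\]
We consider the source $X=(S,V)\in\R^p\times\R^m$ with
\begin{equation}
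K_X=\diag(I_p,\varepsilon I_m),\quad
\Sigma_\ell^{-1}=\alpha^{-1}H_\ell^\top H_\ell+\alpha K_X^{-1},\quad
W=\tfrac12\diag(I_p+qG,\,0), \label{inst}
\end{equation}
where $H_1=[I_p\ H]$ and $H_2=[0\ I_m]$. In effect, agent 1 sees $S+HV$, agent 2 sees $V$, and only $S$ is wanted. Let $a_0=\frac12\tr(I_p+qG)$ and $a_1=\tr G^2$, with both traces taken over $\R^p$.

\begin{Prop}\label{prop:exp}
For the model~(\ref{inst}) and $\varepsilon\le\varepsilon_0$,
\[
\Phi(\mu,W)=a_0+\frac{q^2}4\Big(\omega(G,m)-a_1+O(\lambda^{-1/3})\Big).
\]
Both $\varepsilon_0>0$ and the implied constant can be computed from $G$.
\end{Prop}

\begin{Prop}\label{prop:hard}
No algorithm approximates $\omega(G,m)$ to a requested accuracy for all rational $G\succ0$ and all $m$.
\end{Prop}

These propositions are proved in Appendices~\ref{app:exp} and~\ref{app:hard}.

\subsection{Proof}

Suppose that an algorithm as in Theorem~\ref{thm:unc} exists.

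First, we compute ${\rm T}_\mu(D)$ to any accuracy. Replace $K_X,\Sigma_\ell,D$ by their tensor products with $I_N$. This multiplies the region by exactly $N$. Indeed, the $N$ copies can be coded separately. Conversely, a code of length $n$ for the new model is a code of length $nN$ for the old one, whose distortion is the average of the diagonal blocks. We thus obtain ${\rm T}_\mu(D)$ within $g(NM)/N$, and we can search for an $N$ that makes this as small as desired.

Next, we compute $\Phi(\mu,W)$ for rational data. Clearly $\Phi(\mu,W)\le{\rm T}_\mu(D)+\tr(WD)$ for every $D$. Let $D_0=(D_{\min}+K_X)/2$, and choose a rational $s>0$ with $K_X-D_0\succeq sI$. Time-share any code with a fraction $\theta$ of an optimal scheme for $D_0$. This increases the cost by at most $\theta({\rm T}_\mu(D_0)+\tr(WD_0))$, and it meets a distortion constraint $D_\theta$ with
\[
D_{\min}+\theta sI\preceq D_\theta\preceq K_X-\theta sI .
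\]
A sufficiently fine finite rational grid in $\{D_{\min}\prec D\prec K_X\}$ contains, for each such $D_\theta$, a point $D$ with $D_\theta\preceq D\prec D_\theta+\theta sI$. Hence the minimum of ${\rm T}_\mu(D)+\tr(WD)$ over the grid is within a computable multiple of $\theta$ of $\Phi(\mu,W)$.

For $\mu\le\mu'$ we have $\Phi(\mu,W)\le\Phi(\mu',W)\le(\mu'/\mu)\Phi(\mu,W)$, so the irrational weight $q^2/(2\lambda)$ can be handled by rational approximation. Taking $\varepsilon$ rational and small in Proposition~\ref{prop:exp}, we compute $\omega(G,m)$ to any accuracy. This contradicts Proposition~\ref{prop:hard}.

For the trace constraint, the first step is the same with $d$ replaced by $Nd$. A grid of values of $d$ then computes $\Phi(\mu,I)$. Replacing $X$ and $Y_\ell$ by $OX$ and $OY_\ell$ gives $\Phi(\mu,O^\top O)$ for every rational invertible $O$. Such matrices $O^\top O$ approximate every $W\succeq0$, and
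\[
|\Phi(\mu,W)-\Phi(\mu,W')|\le\|W-W'\|_{\rm op}\tr K_X .
\]
We reach the same contradiction.

\section{Generalization of the Bounds}

Theorems~\ref{thm:outer} and~\ref{thm:gap} also hold for observations $Y_\ell=H_\ell X+N_\ell$ of arbitrary dimensions, with $\cR^{\rm EU}(D)$ given by Theorem~\ref{thm:EU}. In Section~\ref{sec:outer}, the matrix $H$ becomes the stack of the $H_\ell$. In Section~\ref{sec:gap}, if $Y$ has fewer than $M$ coordinates, we take $A$ to be $P^{1/2}$ padded with zero rows. The gap remains $5M$, whatever the dimensions of the observations.

\section{Conclusions}

We gave an outer bound that determines the two-agent vector Gaussian CEO region within five nats per agent and per dimension, and we proved that no computable bound is within a computable $o(M)$. The negative result needs the fewest agents possible, since the one-agent problem is a determinant maximization. It uses unequal weights and unbounded dimension. We do not know whether the plain sum-rate is computable, whether the region is computable for each fixed $M$, or whether Theorem~\ref{thm:gap} has an analogue for $L\ge3$.

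\appendix

\section{Proof of Proposition~\ref{prop:exp}}\label{app:exp}

All vectors in this appendix are blocks of $n$ samples. Implied constants depend only, and computably, on $p$ and $\|G\|_{\rm op}$. We assume $\varepsilon\le1/8$ and $q\|G\|_{\rm op}\le1/2$.

By~(\ref{inst}), $Y_\ell$ can be realized as a sufficient statistic of the pair
\begin{equation}
(H_\ell X+N_\ell',\ X+N_\ell''),\qquad N_\ell'\sim\cN(0,\alpha I),\quad N_\ell''\sim\cN(0,K_X/\alpha), \label{pair}
\end{equation}
with independent noises. The pair can be simulated from $Y_\ell$ with private randomness, so we may assume that agent $\ell$ observes it.

\subsection{Background}

Let $\Xi$ be a centered Gaussian vector with covariance at least $\tau I$. Write $\Xi^{(t)}=\Xi^{(\tau)}+\mathsf B(\tau-t)$ for $0\le t\le\tau$, where $\mathsf B$ is a standard Brownian motion independent of the Gaussian vector $\Xi^{(\tau)}$, and $\Xi^{(0)}=\Xi$. Let $(\Omega,\Omega')$ be conditionally independent of this path given $\Xi$. Define the score and its covariance by
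\[
\rho_t^\Omega=\frac1t\,\E\big[\Xi-\Xi^{(t)}\,\big|\,\Omega,\Xi^{(t)}\big],\qquad
J_t^\Omega=\E\big[\rho_t^\Omega(\rho_t^\Omega)^\top\big].
\]

\begin{Lem}\label{lem:score}
For $0<s<t\le\tau$, we have $\E[\rho_s^\Omega|\Xi^{(s)},\Xi^{(t)}]=0$, $J_s^\Omega\succeq J_t^\Omega$, and $\|\rho_s^\Omega-\rho_t^\Omega\|^2=\tr(J_s^\Omega-J_t^\Omega)$. Moreover,
\begin{align}
\int_0^\tau\tr J_t^\Omega\,dt&\le2I(\Xi;\Omega|\Xi^{(\tau)}), \label{imm1}\\
\int_0^\tau\|\rho_t^{(\Omega,\Omega')}-\rho_t^\Omega\|^2dt&\le2I(\Xi;\Omega'|\Omega,\Xi^{(\tau)}). \label{imm2}
\end{align}
\end{Lem}

\noindent\emph{Proof.} By the Markov property, adding $\Xi^{(t)}$ to the conditioning does not change $\rho_s^\Omega$. This gives the first claim. Given $(\Omega,\Xi,\Xi^{(t)})$, the mean of $\Xi-\Xi^{(s)}$ is $\frac st(\Xi-\Xi^{(t)})$. Hence $\rho_t^\Omega=\E[\rho_s^\Omega|\Omega,\Xi^{(t)}]$, which gives the next two claims.

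Given $\Xi^{(\tau)}$, the vector $\Xi^{(t)}$ is an observation of $\Xi$ in white Gaussian noise at signal-to-noise ratio $1/t-1/\tau$. Apply the I-MMSE formula~\cite{GSV} conditionally on $\Omega$ and on $(\Omega,\Omega')$, and subtract. The two mean square errors differ by $t^2\|\rho_t^{(\Omega,\Omega')}-\rho_t^\Omega\|^2$, so
\[
2I(\Xi^{(s)};\Omega'|\Omega,\Xi^{(\tau)})=\int_s^\tau\|\rho_t^{(\Omega,\Omega')}-\rho_t^\Omega\|^2dt .
\]
Data processing gives~(\ref{imm2}). Inequality~(\ref{imm1}) is the special case in which the conditioning variable is constant.\hfill$\square$

\medskip
We also use Mehler's formula~\cite[Chapter~4]{Janson}. Let $Z,V$ be jointly Gaussian, with all squared canonical correlations at most $r$. If $f_j(Z)$ has Hermite degree exactly $j$, then so does $\E[f_j(Z)|V]$, and
\[
\|\E[f_j(Z)|V]\|^2\le r^j\|f_j(Z)\|^2 .
\]
Equality holds if $Z,V$ have equal dimension and all squared canonical correlations equal $r$.

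\subsection{Achievability}

Fix $n$ and $\Pi$ as in~(\ref{omega}). Put $C=\Pi^\perp G\Pi^\perp$, $P'=I-H^\top\Pi H$ and $\delta=q/\lambda\ge\alpha$. Then $P'$ is a projection of rank $mn-\tr\Pi$, and $CH=CHP'$. We use the Berger--Tung scheme on blocks of $n$ samples, with test channels
\begin{align*}
U_1&=(qC)^{1/2}(S+HV+N_1')+Z_1,& Z_1&\sim\cN(0,I-qC),\\
U_2&=P'(V+N_2')+Z_2,& Z_2&\sim\cN(0,\delta I).
\end{align*}
The decoder forms
\[
U=U_1-(qC)^{1/2}HU_2=(qC)^{1/2}(S+N)+Z_1,
\]
where $N=N_1'-HN_2'-HZ_2$ has covariance at most $3\delta I$. The estimate $(qC)^{1/2}U$ of $S$ has error covariance at most $I-qC+O(q^2\delta)I$. When $U_2$ is decoded first, the rates satisfy
\begin{align*}
nR_2&=\tfrac12(mn-\tr\Pi)\log\big(1+(\varepsilon+\alpha)/\delta\big)=\tfrac\lambda2(mn-\tr\Pi)+O(n\log\lambda),\\
nR_1&\le h(U)-h(Z_1)\le\frac12\log\frac{|I+3\delta qC|}{|I-qC|}
=\frac q2\tr C+\frac{q^2}4\|C\|_F^2+O(nq^2/\lambda).
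\end{align*}
Adding the three parts of the cost gives
\[
n\Phi\le na_0+\frac{q^2}4\Big(\|G-C\|_F^2+mn-\tr\Pi-na_1+O\big(n\lambda^{-1}\log\lambda\big)\Big).
\]
Taking the infimum over $n$ and $\Pi$ proves the upper bound.

\subsection{Converse}

Reveal $X+N_\ell''$ and $N_\ell'$, $\ell=1,2$, to all terminals. Conditionally, $X$ is Gaussian with a known mean and covariance $K_X/(1+2\alpha)$. Fix a realization whose conditional cost is at most the average, subtract the mean and rescale. We obtain a deterministic code in which
\[
B_1\ \text{is a function of}\ Y:=S+HV,\qquad B_2\ \text{is a function of}\ V,
\]
and the cost has grown by a factor of at most $1+2\alpha$. Since $\Phi\le a_0=O(1)$ and $\alpha=q^3$, it suffices to bound the cost $\kappa$ of such codes. The zero-rate code has cost $a_0$, so we may assume $\kappa\le a_0$.

\medskip\noindent\emph{Step 1: the basic inequality.}
Let $qC$ be the covariance of $\E[S|B_1,B_2]$, a $pn\times pn$ matrix, and let $\iota=I(V;B_1|S,B_2)$. As $B_2$ is independent of $S$,
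\[
nR_1\ge I(S;B_1,B_2)+\iota\ge-\frac12\log|I-qC|+\iota\ge\frac q2\tr C+\frac{q^2}4\|C\|_F^2+\iota .
\]
Also $n\kappa=nR_1+\mu nR_2+na_0-\frac q2\tr C-\frac{q^2}2\tr(GC)$. Therefore
\begin{equation}
n\kappa\ge na_0+\frac{q^2}4\big(\|G-C\|_F^2-na_1\big)+\mu nR_2+\iota . \label{basic}
\end{equation}
From $\kappa\le a_0$ we get $\|G-C\|_F^2\le na_1$ and
\begin{equation}
\tr C=O(n),\qquad \iota=O(q^2n),\qquad 2nR_1\le q\tr C+O(q^2n). \label{apriori}
\end{equation}

\medskip\noindent\emph{Step 2: a statistic of $B_1$ whose mean is almost linear in $V$.}
Apply Lemma~\ref{lem:score} with $\Xi=Y$, $\tau=1$ and $\Omega=B_1$, and omit the superscript. The pair $(Y^{(1)},Y)$ has the law of $(HV,Y)$. Hence $J_1$ is the covariance of $\E[S|B_1,V]$, and $J_t\succeq J_1\succeq qC$ for all $t$. By~(\ref{imm1}) and monotonicity,
\[
2nR_1\ge q\tr C+\tfrac14\tr(J_{1/4}-qC).
\]
Put $\rho=\rho_{1/2}$ and $J=J_{1/2}$. Using~(\ref{apriori}), we obtain
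\begin{equation}
J\succeq qC,\qquad \|\rho\|^2=O(qn),\qquad \|\rho-\rho_{1/4}\|^2=O(q^2n). \label{rho}
\end{equation}

We realize these scores as follows. Split $S=S_0+S'+S''$ into independent Gaussian vectors, independent of $V$, with covariances $\frac12I+\varepsilon HH^\top$, $\frac14I-\varepsilon HH^\top$ and $\frac14I$. Then $Z=S'+HV\sim\cN(0,\frac14I)$, and we may take $Y^{(1/2)}=S_0$ and $Y^{(1/4)}=S_0+Z$. In particular, $\rho$ is a function of $(B_1,S_0)$.

Let $f(Z)=\E[\rho|Z]$. By Lemma~\ref{lem:score}, $f(Z)=\E[\rho-\rho_{1/4}|Z]$. Thus $f(Z)$ has mean zero and $\|f(Z)\|^2=O(q^2n)$. By the symmetry between $Z$ and $S''$,
\[
\E[\rho Z^\top]=\tfrac12\E[\rho(Z+S'')^\top]=\tfrac14J .
\]
So the Hermite expansion of $f$ is $JZ+\sum_{j\ge2}f_j(Z)$. Since $\rho$ and $V$ are conditionally independent given $Z$,
\begin{equation}
\E[\rho|V]=JHV+\psi,\qquad \psi=\sum_{j\ge2}\E[f_j(Z)|V]. \label{lin}
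\end{equation}
The squared canonical correlations of $Z$ and $V$ equal $4\varepsilon$. Let $V^{(t)}$, $0\le t\le\varepsilon$, be the path associated with $\Xi=V$ and $\tau=\varepsilon$, taken independent of $(S_0,S',S'')$. Mehler's formula, applied twice, gives
\begin{align}
\big\|\psi-\E[\psi|V^{(t)}]\big\|^2
&\le\sum_{j\ge2}\big(1-(1-t/\varepsilon)^j\big)(4\varepsilon)^j\|f_j(Z)\|^2 \nonumber\\
&\le\frac t\varepsilon\sum_{j\ge2}j(4\varepsilon)^j\|f_j(Z)\|^2=O(t\varepsilon q^2n). \label{nonlin}
\end{align}

\medskip\noindent\emph{Step 3: agent 2 must resolve $V$ in the directions that agent 1 uses.}
Define
\[
e_t=V-\E[V|B_2,V^{(t)}],\qquad E_t=\frac1t\E[e_te_t^\top],\qquad
\Delta_t=\frac1t\E[e_t|B_1,S_0,B_2,V^{(t)}].
\]
Then $0\preceq E_t\preceq I$. Apply Lemma~\ref{lem:score} with $\Xi=V$, $\Omega=B_2$ and $\Omega'=(B_1,S_0)$. Here $V^{(\varepsilon)}=0$, $J_t^\Omega=(I-E_t)/t$, and $\Delta_t$ is the difference of the two scores. Also $I(V;B_1,S_0|B_2)\le I(V;B_1,S|B_2)=\iota$. Hence
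\begin{equation}
\int_0^\varepsilon\tr(I-E_t)\frac{dt}t\le2nR_2,\qquad
\int_0^\varepsilon\|\Delta_t\|^2dt\le2\iota . \label{two}
\end{equation}

We evaluate $\E\langle H^\top\rho,e_t\rangle$ in two ways. Since $\rho$ is a function of $(B_1,S_0)$, it equals $t\,\E\langle H^\top\rho,\Delta_t\rangle$, which is at most $t\|\rho\|\|\Delta_t\|$. On the other hand, $\rho$ and $e_t$ are conditionally independent given $V$, and $e_t$ is orthogonal to all functions of $(B_2,V^{(t)})$. So by~(\ref{lin}),
\[
\E\langle H^\top\rho,e_t\rangle=t\tr(H^\top JHE_t)+\E\big\langle H^\top(\psi-\E[\psi|V^{(t)}]),e_t\big\rangle .
\]
By~(\ref{nonlin}) and $\|e_t\|^2\le tmn$, the last term is $O(tq\sqrt\varepsilon\,n)$. Together with~(\ref{rho}), this gives
\begin{equation}
q\tr(H^\top CHE_t)\le O(\sqrt{qn})\,\|\Delta_t\|+O(q\sqrt\varepsilon\,n). \label{scale}
\end{equation}

Let $\bar E$ be the average of $E_t$ under the probability measure $dt/(\lambda t)$ on $[q,\varepsilon]$. By the Cauchy--Schwarz inequality, (\ref{two}) and~(\ref{apriori}),
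\[
\int_q^\varepsilon\|\Delta_t\|\frac{dt}t\le\sqrt{2\iota/q}=O(\sqrt{qn}).
\]
Averaging~(\ref{scale}), and using the first part of~(\ref{two}), we get
\begin{equation}
\tr(H^\top CH\bar E)=O(n/\lambda),\qquad \mu nR_2\ge\frac{q^2}4\tr(I-\bar E). \label{key}
\end{equation}

\medskip\noindent\emph{Step 4: rounding to a projection.}
Put $\beta=\lambda^{-1/3}$. Let $P$ be the spectral projection of $\bar E$ for $[\beta,1]$, and let $\Pi=HPH^\top$. Since $\beta P\preceq\bar E\preceq P+\beta I$, we have
\[
\tr(C\Pi)=O(\beta^2n),\qquad \tr(I-\bar E)\ge mn-\tr\Pi-\beta mn .
\]
Let $G'=G-\Pi^\perp G\Pi^\perp=\Pi G+\Pi^\perp G\Pi$. Then $\tr(GG')=\|G'\|_F^2$, and
\[
|\tr(CG')|\le2\|G\|_{\rm op}\sqrt{\tr(C\Pi)\tr C}=O(\beta n).
\]
Consequently,
\[
\|G-C\|_F^2\ge2\tr\big((G-C)G'\big)-\|G'\|_F^2\ge\|G'\|_F^2-O(\beta n).
\]
Substituting these estimates and~(\ref{key}) into~(\ref{basic}) gives $\kappa\ge a_0+\frac{q^2}4(\omega(G,m)-a_1-O(\beta))$, as required.

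\section{Proof of Proposition~\ref{prop:hard}}\label{app:hard}

\subsection{Background}

A game has finitely many questions and answers, a rational distribution on pairs of questions, and a rule that says which pairs of answers win on each pair of questions. A synchronous strategy assigns to each question $x$ orthogonal projections $\{P_{x,a}\}_a$ on some $\mathbb C^n$ with $\sum_aP_{x,a}=I$. It answers $(a,b)$ to $(x,y)$ with probability $\frac1n\tr(P_{x,a}P_{y,b})$.

\begin{Theo}[{\cite{JNVWY}; in this form, \cite[Theorem~1.1]{BCV}}]\label{thm:mip}
There is an algorithm that maps each Turing machine to a game with the following properties. If the machine halts, some synchronous strategy wins with probability $1$. Otherwise, every synchronous strategy wins with probability at most $1/2$.
\end{Theo}

We pass from the game to its graph, following~\cite{MRV}; see~\cite{MSSV} for a gap-preserving version of this step. Let the game have $k$ questions. Say that $(x,a)$ and $(y,b)$ \emph{conflict} if, in one of the two orders, the questions have positive probability and the answers lose. The vertices are the pairs $(x,a)$ that do not conflict with themselves. We number them $1,\ldots,m$; if there are none, the game has no perfect strategy. Two distinct vertices are adjacent if they conflict or have the same question.

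\subsection{Encoding the Graph in the Eigenvectors of a Matrix}

Let $\mathsf{Adj}$ be the adjacency matrix, and let $f_1,\ldots,f_m$ be the columns of $F=(I+\frac1{2m}\mathsf{Adj})^{1/2}$. These are unit vectors. For $v\ne w$, $\langle f_v,f_w\rangle$ is $\frac1{2m}$ if $v,w$ are adjacent and $0$ otherwise. Also $\frac12I\preceq F^2\preceq\frac32I$. Define
\[
\theta_v=\frac14+\frac v{10m},\qquad A=F\diag(\theta_1,\ldots,\theta_m)F^{-1},\qquad \Theta=\frac{A+A^\top}2 .
\]
Then $Af_v=\theta_vf_v$. Since $\|A-\frac14I\|_{\rm op}\le\sqrt3/10$, we have $0\prec\Theta\prec\frac12I$. For an orthogonal projection $P$ on $\R^m\otimes\R^n$, put
\begin{equation}
\Psi(P)=\|AP-P\Theta P\|_F^2=\tr(PA^\top A)-\tr(P\Theta P\Theta). \label{Psi}
\end{equation}
The two expressions agree because $P\Theta P$ is the symmetric part of $PAP$.

\begin{Lem}\label{lem:game}
One can compute an integer $c\ge2$ with the following property. If the machine halts, there are $n$ and $P$ with $\tr P=kn$ and $\Psi(P)=0$. Otherwise, $\tr P-c\Psi(P)\le(k-\frac12)n$ for all $n$ and $P$.
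\end{Lem}

\noindent\emph{Proof.} Suppose the machine halts. Take a perfect strategy, and make it real by doubling the dimension. Its projections vanish on self-conflicting pairs and satisfy $P_vP_w=0$ for adjacent $v,w$. Hence $P=\sum_vf_vf_v^\top\otimes P_v$ is a sum of mutually orthogonal projections, and $\tr P=kn$. The matrix $AP=\sum_v\theta_vf_vf_v^\top\otimes P_v$ is symmetric and equals $PAP$. It therefore equals $P\Theta P$, and $\Psi(P)=0$.

Conversely, let $P$ be any projection, and write $\Psi=\Psi(P)$. We construct a strategy from $P$. Implied constants below depend only, and computably, on $m$. Let $\{u_j\}$ be an orthonormal basis of the range of $P$ with $P\Theta Pu_j=\lambda_ju_j$. Then
\[
\Psi=\sum_j|(A-\lambda_j)u_j|^2 .
\]
Assign $u_j$ to a vertex $v$ for which $\theta_v$ is nearest to $\lambda_j$, so that $|\theta_w-\lambda_j|\ge\frac1{20m}$ for $w\ne v$. Writing $u_j=\sum_wf_w\otimes y_w$, we find
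\[
{\rm dist}(u_j,f_v\otimes\R^n)^2\le\frac32\sum_{w\ne v}|y_w|^2\le1200\,m^2|(A-\lambda_j)u_j|^2 .
\]
Let $U_v$ have as its columns the vectors assigned to $v$, and let $Z_v=(f_v^\top\otimes I)U_v$. Both matrices have operator norm at most $1$, and $\|U_v-f_v\otimes Z_v\|_F^2=O(\Psi)$. Hence
\[
\|U_v^\top U_w-\langle f_v,f_w\rangle Z_v^\top Z_w\|_F^2=O(\Psi).
\]
As the $u_j$ are orthonormal, this gives
\begin{equation}
\|Z_v^\top Z_v-I\|_F^2=O(\Psi),\qquad \|Z_v^\top Z_w\|_F^2=O(\Psi)\quad\text{for adjacent }v,w. \label{orth}
\end{equation}

For a question $x$, concatenate the matrices $Z_v$ of its vertices into an $n\times n_x$ matrix $Z^x$. Then $\sum_xn_x=\tr P$, and $\|(Z^x)^\top Z^x-I\|_F^2=O(\Psi)$ by~(\ref{orth}). Since $Z^x$ has rank at most $n$, it follows that $(n_x-n)^+=O(\Psi)$. Keep $n_x'=\min(n,n_x)$ of the columns, and replace all singular values of the remaining matrix by $1$. Because $|\sigma-1|\le|\sigma^2-1|$ for $\sigma\ge0$, this moves that matrix by $O(\sqrt\Psi)$ in Frobenius norm.

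The new columns for each question are orthonormal. Let $P_v$ project onto the span of those that belong to $v$. By~(\ref{orth}), $\tr(P_vP_w)=O(\Psi)$ for adjacent $v,w$. For each question $x$, add the leftover projection, of rank $n-n_x'$, to an arbitrary answer. This is a synchronous strategy. On each question pair of positive probability, it loses with probability at most
\[
\frac1n\Big(\sum_x(n-n_x')+O(\Psi)\Big)\le\frac{kn-\tr P+c\Psi}n
\]
for a computable integer $c\ge2$. If the machine does not halt, the right-hand side is at least $1/2$ by Theorem~\ref{thm:mip}.\hfill$\square$

\subsection{The Reduction}

Let $p=2m$, and define
\[
C=\Big(\tfrac12\big((1-\tfrac1c)I+A^\top A-2\Theta^2\big)\Big)^{1/2},\qquad
G=\begin{pmatrix}\Theta&C\\ C&I+C\Theta^{-1}C\end{pmatrix}.
\]
The square root exists because $2\Theta^2\prec\frac12I$, and $G\succ0$ by the Schur complement criterion. For $\Pi=HPH^\top$, (\ref{Psi}) gives
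\begin{align*}
\|G-\Pi^\perp G\Pi^\perp\|_F^2&=2\tr(\Pi G^2)-\tr(\Pi G\Pi G)\\
&=2\tr\big(P(\Theta^2+C^2)\big)-\tr(P\Theta P\Theta)=\Psi(P)+(1-\tfrac1c)\tr P .
\end{align*}
Therefore
\[
\omega(G,m)=m-\frac1c\,\sup_{n,P}\frac{\tr P-c\Psi(P)}n .
\]
By Lemma~\ref{lem:game}, $\omega(G,m)\le m-k/c$ if the machine halts, and $\omega(G,m)\ge m-k/c+1/(2c)$ otherwise.

The entries of $G$ are computable. Uniformly in $n$ and $\Pi$, the quantity $n^{-1/2}\|G-\Pi^\perp G\Pi^\perp\|_F$ is a seminorm in the $p\times p$ matrix $G$ that is bounded by its Frobenius norm. We can thus replace $G$ by a rational positive definite matrix while changing $\omega$ by less than $1/(8c)$. Approximating the new value within $1/(8c)$ would decide whether the machine halts. This proves Proposition~\ref{prop:hard}.

\begin{thebibliography}{99}

\bibitem{BZV} T.~Berger, Z.~Zhang, and H.~Viswanathan. The CEO problem. \emph{IEEE Trans. Inf. Theory}, 42(3), 1996.

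\bibitem{VB} H.~Viswanathan and T.~Berger. The quadratic Gaussian CEO problem. \emph{IEEE Trans. Inf. Theory}, 43(5), 1997.

\bibitem{Oohama} Y.~Oohama. Rate-distortion theory for Gaussian multiterminal source coding systems with several side informations at the decoder. \emph{IEEE Trans. Inf. Theory}, 51(7), 2005.

\bibitem{PTR} V.~Prabhakaran, D.~Tse, and K.~Ramchandran. Rate region of the quadratic Gaussian CEO problem. In \emph{IEEE ISIT}, 2004.

\bibitem{Tung} S.-Y. Tung. \emph{Multiterminal source coding}. PhD thesis, Cornell University, 1978.

\bibitem{TV} S.~Tavildar and P.~Viswanath. On the sum-rate of the vector Gaussian CEO problem. In \emph{Asilomar Conf. on Signals, Systems and Computers}, 2005.

\bibitem{CW} J.~Chen and J.~Wang. On the vector Gaussian CEO problem. In \emph{IEEE ISIT}, 2011.

\bibitem{EU} E.~Ekrem and S.~Ulukus. An outer bound for the vector Gaussian CEO problem. \emph{IEEE Trans. Inf. Theory}, 60(11), 2014. Theorem numbers refer to arXiv:1202.0536.

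\bibitem{Oohama2} Y.~Oohama. Distributed source coding of correlated Gaussian sources. arXiv:1007.4418.

\bibitem{WC13} J.~Wang and J.~Chen. Vector Gaussian two-terminal source coding. \emph{IEEE Trans. Inf. Theory}, 59(6), 2013.

\bibitem{WC14} J.~Wang and J.~Chen. Vector Gaussian multiterminal source coding. \emph{IEEE Trans. Inf. Theory}, 60(9), 2014.

\bibitem{Wagner} A.~B. Wagner. On distributed compression of linear functions. \emph{IEEE Trans. Inf. Theory}, 57(1), 2011.

\bibitem{KP} D.~Krithivasan and S.~S. Pradhan. Lattices for distributed source coding: Jointly Gaussian sources and reconstruction of a linear function. \emph{IEEE Trans. Inf. Theory}, 55(12), 2009.

\bibitem{RW} M.~S. Rahman and A.~B. Wagner. Rate region of the vector Gaussian one-helper source-coding problem. arXiv:1112.6367.

\bibitem{UAZ} Y.~U\u{g}ur, I.~E. Aguerri, and A.~Zaidi. Vector Gaussian CEO problem under logarithmic loss and applications. arXiv:1811.03933.

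\bibitem{EUsum} E.~Ekrem and S.~Ulukus. Optimal sum-rate of the vector Gaussian CEO problem. arXiv:1202.1254.

\bibitem{XW} Y.~Xu and Q.~Wang. Rate region of the vector Gaussian CEO problem with the trace distortion constraint. arXiv:1401.6258.

\bibitem{WTV} A.~B. Wagner, S.~Tavildar, and P.~Viswanath. Rate region of the quadratic Gaussian two-encoder source-coding problem. \emph{IEEE Trans. Inf. Theory}, 54(5), 2008.

\bibitem{WCW} J.~Wang, J.~Chen, and X.~Wu. On the sum rate of Gaussian multiterminal source coding: New proofs and results. \emph{IEEE Trans. Inf. Theory}, 56(8), 2010.

\bibitem{Li} C.~T. Li. Undecidability of network coding, conditional information inequalities, and conditional independence implication. \emph{IEEE Trans. Inf. Theory}, 69(6), 2023.

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.

\bibitem{Tarski} A.~Tarski. \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press, 1951.

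\bibitem{ZF} R.~Zamir and M.~Feder. On universal quantization by randomized uniform/lattice quantizers. \emph{IEEE Trans. Inf. Theory}, 38(2), 1992.

\bibitem{KM} J.~K\"orner and K.~Marton. How to encode the modulo-two sum of binary sources. \emph{IEEE Trans. Inf. Theory}, 25(2), 1979.

\bibitem{GSV} D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inf. Theory}, 51(4), 2005.

\bibitem{Janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{BCV} L.~Bowen, M.~Chapman, and T.~Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{MRV} L.~Man\v{c}inska, D.~E. Roberson, and A.~Varvitsiotis. Deciding the existence of perfect entangled strategies for nonlocal games. arXiv:1506.07429.

\bibitem{MSSV} L.~Man\v{c}inska, P.~Spaas, T.~Spirig, and M.~Vernooij. Gap-preserving reductions and RE-completeness of independent set games. arXiv:2505.05253.

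\end{thebibliography}
\end{document}
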